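\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Collisions of Dyson Brownian Motion and Positive Solutions\\ of the Knizhnik--Zamolodchikov System of a Reflection Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
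\maketitle

\begin{abstract}
For $0<\kappa<\frac12$ the radial Dunkl process of a finite reflection group, which for the symmetric group is Dyson Brownian motion with $\beta=2\kappa$, hits the walls of its chamber. We attach to each wall an idempotent of the Hecke algebra with parameter $q=e^{2\pi\ii\kappa}$, and multiply these idempotents in the order of the collisions. The product is unbounded in general. We prove that it is integrable and that its expectation is given by a Knizhnik--Zamolodchikov system. On the torus the resulting semigroup has the vector-valued Jack wavefunctions as eigenfunctions. The main consequence is a deformation of the Kazhdan--Lusztig character formula. Replace the exponentials in its numerator by the asymptotically free solutions of the Bessel system, and evaluate the Kazhdan--Lusztig polynomials at $q$. The resulting functions are strictly positive on the chamber, for every finite reflection group and all $0\le\kappa\le1$. For $0<\kappa<\frac12$ we also attach to each left cell a canonical positive homogeneous solution.
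\end{abstract}

\noindent\emph{Key words:} vector-valued Jack polynomials; Knizhnik--Zamolodchikov equations; Dyson Brownian motion; Kazhdan--Lusztig basis

\noindent\emph{Mathematics Subject Classification:} 33C52; 20C08; 60J60; 32G34

\section{Introduction}

The symmetric Jack polynomials with parameter $\kappa>0$ carry two positive structures. They are orthogonal on the torus for the weight $\psi_0^2$, where
\[
\psi_0(x)=\prod_{1\le i<j\le N}|x_i-x_j|^{\kappa},
\]
and they are the eigenfunctions of a Markov process, Dyson Brownian motion on the circle. The second structure comes from the fact that $\psi_0$ is a positive ground state of the Calogero--Sutherland Hamiltonian.

Griffeth \cite{Griffeth} defined Jack polynomials with values in an irreducible module $\tau$ of the symmetric group. Dunkl \cite{Dunkl1} determined the first structure for them. The function $\psi_0$ is replaced by a matrix solution $L$ of a system of Knizhnik--Zamolodchikov (KZ) type, and the weight is $L^*HL$ with a constant positive-definite matrix $H$. This is valid for $|\kappa|<1/h_\tau$, where $h_\tau$ is the largest hook-length. The products of $L$ with symmetric Jack polynomials are Calogero--Sutherland wavefunctions \cite{Dunkl2}. Shelley-Abrahamson \cite{SA} constructed matrix weights for all finite reflection groups and related them to Hermitian forms on modules of the Hecke algebra. The parameter of that algebra lies on the unit circle, and the interval about zero on which the forms are definite shrinks as the partition grows.

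This paper constructs the second structure. It exists on an interval which depends neither on the group nor on the module, and it is expressed in the Kazhdan--Lusztig basis.

Let $W$ be a finite reflection group with chamber $\cC$, let $0<\kappa<\frac12$ and $v=e^{\ii\pi\kappa}$. Each simple reflection $s$ gives an idempotent $e_s=(T_s+v^{-1})/(v+v^{-1})$ of the Hecke algebra $\cH$. If the radial Dunkl process $X$ visits the walls of $s_1,s_2,\dots,s_m$, in this order, up to time $t$, set
\[
M_t=e_{s_1}e_{s_2}\cdots e_{s_m}.
\]
We show that $F\mapsto\EE_x[M_tF(X_t)]$ is the heat semigroup on the wavefunctions of a KZ system. On the torus this is a Feynman--Kac formula for the vector-valued Jack polynomials (Theorem~\ref{torus}). If $X$ is given a drift $\lambda\in\cC$, then the collisions eventually stop, and we find (Theorem~\ref{collision})
\begin{gather}
\EE_x^\lambda[M_\infty]=\sum_{w\in W}\frac{\Phi_w(x)}{J(x)}\,C_w,\label{i1}\\
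\Phi_w:=\sum_{y\ge w}(-v)^{\ell(w)-\ell(y)}P_{w_0y,w_0w}\big(v^2\big)\,\Psi_y.\label{i2}
\end{gather}
Here $C_w$ and $P_{y,w}$ are the Kazhdan--Lusztig basis and polynomials, and $J$ is a multiple of the generalized Bessel function. The function $\Psi_y$ is the solution of the Bessel system which behaves like $e^{\ip{x}{y\lambda}}\prod_{\alpha>0}\ip{\alpha}{x}^{-\kappa}$ on $\ii\cC$. In rank one, \eqref{i1} says that a Bessel process with drift avoids the origin with probability $I_{1/2-\kappa}(\lambda x)/I_{\kappa-1/2}(\lambda x)$.

The terms of \eqref{i2} are complex and cancel heavily. Our main result (Theorem~\ref{main}) is that
\[
\Phi_w(x)>0\qquad\text{for all } w\in W,\quad x,\lambda\in\cC,\quad 0\le\kappa\le1 .
\]
There is a companion result for $\lambda=0$: each left cell has a canonical positive homogeneous solution (Theorem~\ref{PF}). For the symmetric group it is the product of $L$, on the real chamber, with the symmetric $\tau$-valued polynomial of least degree.

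The difficulty is the integrability of $M_t$. In the range treated in \cite{Dunkl1} the $e_s$ are orthogonal projections for $H$, so that $M_t$ is a contraction. Outside it $M_t$ can grow exponentially with the number of factors. For example, if $ss'$ has order three and $\kappa>\frac13$, then $e_se_{s'}$ has the eigenvalue $(2\cos\pi\kappa)^{-2}>1$. A path passing close to a corner of the chamber produces many factors. We use the fact that $M_t$ has nonnegative coordinates in the basis $C_w$. The expectation of its norm is therefore the norm of its expectation, and the latter is computed by polynomial wavefunctions. The estimate is closed by induction on the rank.

Some special cases and ingredients are known. For a Weyl group, $\kappa=0$ and integral $\lambda$, the function $\Phi_w$ is the numerator of the character of an irreducible highest weight module, by the Kazhdan--Lusztig conjecture \cite{KL} as proved by Beilinson--Bernstein and Brylinski--Kashiwara. For $w=1$ it is a Bessel function times a power of the discriminant, and is positive by R\"osler's theorem \cite{Rosler}. The interpretation of the Weyl numerator as a non-exit probability appears in Biane, Bougerol and O'Connell \cite{BBO}. For Temperley--Lieb modules, positive homogeneous solutions are known from multiple Schramm--Loewner evolutions; see Feng, Liu, Peltola and Wu \cite{FLPW}, and Cardy \cite{Cardy} for the link with the Calogero--Sutherland model. At $\kappa=0$ the counterparts of our homogeneous solutions are Joseph's Goldie rank polynomials \cite{Joseph}, and Perron--Frobenius properties of cells were found by Kildetoft and Mazorchuk \cite{KM} and Lusztig \cite{Lusztig2}. The device of inserting a projection at each visit to the boundary comes from the heat equation for differential forms (Airault, Ikeda--Watanabe; see Hsu \cite{Hsu}), where the projections are orthogonal. The asymptotic solutions $\Psi_y$ were studied by R\"osler and de Jeu \cite{RdJ}, and their Stokes phenomenon in type $A$ recently by Morikawa \cite{Morikawa}.

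The sections are arranged as follows.
\begin{itemize}\itemsep=0pt
\item Section \ref{s:mod}: the Hecke algebra, its ordered modules, and an inequality for degrees.
\item Section \ref{s:sys}: the differential systems, their wavefunctions, and the behavior at a wall.
\item Section \ref{s:bds}: a scalar majorant for all wavefunctions.
\item Section \ref{s:proc}: the process, the product $M_t$, and a martingale.
\item Section \ref{s:int}: the integrability of $M_t$.
\item Section \ref{s:tor}: the formula on the torus.
\item Section \ref{s:bes}: the proof of \eqref{i1} and of the positivity of $\Phi_w$.
\item Section \ref{s:cell}: homogeneous solutions and left cells.
\end{itemize}

\section{Modules of the Hecke algebra}\label{s:mod}

Let $W$ be a finite reflection group on $V=\mathbb R^n$, with simple reflections $S$, longest element $w_0$, and positive roots $R_+$ of length one. The rank is $k:=\#S$, and $\nu:=\#R_+$. We allow $k<n$, and write $x=x'+x''$ with $x'$ in the span of the roots and $x''$ fixed by $W$. Set
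\[
\Delta(x):=\prod_{\alpha\in R_+}\ip\alpha x,\qquad \cC:=\{x\colon\ip\alpha x>0\text{ for all }\alpha\in R_+\}.
\]
Let $\cC'$ be the set of points of $\overline\cC$ lying on at most one mirror. The remaining points of $\overline\cC$ are \emph{corners}. The stabilizer of a point of $\overline\cC$ is the group $W_I$ generated by some $I\subset S$. Unless stated otherwise, $0<\kappa<\frac12$. Constants denoted by $c$ may depend on $\kappa$ and change from line to line.

Put $v:=e^{\ii\pi\kappa}$. The complex algebra $\cH$ has generators $T_s$, $s\in S$, subject to the braid relations and $(T_s-v)(T_s+v^{-1})=0$. We use the following formulas from \cite{KL}:
\begin{gather}
C_w=\sum_{y\le w}v^{\ell(y)-\ell(w)}P_{y,w}\big(v^2\big)T_y=\sum_{y\le w}v^{\ell(w)-\ell(y)}P_{y,w}\big(v^{-2}\big)T_{y^{-1}}^{-1},\label{KL1}\\
T_y=\sum_{w\le y}(-v)^{\ell(w)-\ell(y)}P_{w_0y,w_0w}\big(v^2\big)C_w,\label{KL2}\\
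C_sC_w=\begin{cases}(v+v^{-1})C_w,& sw<w,\\ C_{sw}+\sum_{y<w,\ sy<y}\mu(y,w)C_y,& sw>w.\end{cases}\label{KL3}
\end{gather}
There is a similar rule for $C_wC_s$. The integers $\mu(y,w)$ are nonnegative for every Coxeter group, by the theorem of Elias and Williamson \cite{EW}. Since $v+v^{-1}=2\cos\pi\kappa>0$, left and right multiplication by the idempotents
\[
e_s:=\frac{C_s}{v+v^{-1}}
\]
preserve the cone $\cH_+:=\sum_w\mathbb R_{\ge0}C_w$. Note that $T_s=ve_s-v^{-1}(1-e_s)$.

\begin{Definition}
An \emph{ordered module} is a finite-dimensional $\cH$-module $U$ with a basis in which every $e_s$ has a nonnegative matrix. It is \emph{connected} if for each position $(i,j)$ some product of the $e_s$, possibly empty, has a positive entry in that position.
\end{Definition}

The algebra $\cH$ with the basis $\{C_w\}$ is an ordered module. The left cell modules and their transposes are ordered and connected. In an ordered module let $|u|$ be the sum of the moduli of the coordinates of $u$, and for $a\in\cH$ let $\|a\|_U$ be the sum of the moduli of the entries of its matrix. This seminorm is submultiplicative, and it is additive on elements with nonnegative matrices. Write $\|a\|:=\|a\|_\cH$. The operator norm of $a$ on any fixed module is at most $c\|a\|$.

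For an irreducible representation $\sigma$ of $W$ let $c_\sigma$ be the scalar by which $\sum_{\alpha\in R_+}s_\alpha$ acts. Fix $\varepsilon_0$ with $0<\varepsilon_0<\min(\kappa,1-2\kappa)$, and set
\[
\gamma_0:=-\kappa(\nu-1).
\]

\begin{Lemma}\label{expo}
Suppose $k\ge2$ and $\sigma$ occurs in the homogeneous polynomials of degree $d$. Then $d+\kappa(c_\sigma-\nu)>\gamma_0+\varepsilon_0$.
\end{Lemma}

\begin{proof}
We may take $d$ minimal, so that $\sigma$ occurs in degree $d$ of the coinvariant algebra. By the symmetry of the fake degrees \cite{BL,Opdam2}, some irreducible representation occurs there in degree $\nu-c_\sigma-d$. The top degree is $\nu$, so $d+c_\sigma\ge0$. If $d\ge1$, then $d+\kappa c_\sigma=(1-\kappa)d+\kappa(d+c_\sigma)\ge1-\kappa$. If $d=0$, then $\sigma$ is trivial and $d+\kappa c_\sigma=\kappa\nu\ge2\kappa$. In both cases $d+\kappa c_\sigma>\kappa+\varepsilon_0$.
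\end{proof}

\section{The differential system}\label{s:sys}

Let $\tau$ be a representation of $W$ on a finite-dimensional space $V_\tau$. Let $\Omega$ be $V_{\mathbb C}$, or a ball in $V_{\mathbb C}$ centered at a real point fixed by $W$. Let $B$ be a holomorphic $\operatorname{End}(V_\tau)$-valued one-form on $\Omega$ with $B_{w\xi}(wx)=\tau(w)B_\xi(x)\tau(w)^{-1}$. By a \emph{KZ system} we mean an integrable system of the form
\begin{equation}\label{sys}
\partial_\xi L(x)=L(x)\bigg\{\kappa\sum_{\alpha\in R_+}\frac{\ip\alpha\xi}{\ip\alpha x}\big(\tau(s_\alpha)-I\big)+B_\xi(x)\bigg\},\qquad \xi\in V.
\end{equation}
Fix an invertible solution $L(x)\colon V_\tau\to U$ on $\Omega\cap\cC$. A map $f\colon\Omega\to V_\tau$ is \emph{symmetric} if $f(wx)=\tau(w)f(x)$ for all $w$. A \emph{wavefunction} is a product $F=Lf$ with $f$ symmetric and holomorphic.

The definition is local. Near a point with stabilizer $W_I$, the terms of \eqref{sys} which are regular at that point can be absorbed in $B$. The result is a KZ system for $W_I$, and wavefunctions restrict to wavefunctions.

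\begin{Lemma}\label{wall}
The space $U$ is an $\cH$-module in such a way that the following holds. Near a point of $\cC'$ on the wall of $s$, with $z=\ip{\alpha_s}x$,
\begin{equation}\label{local}
L(x)=\big(e_s+z^{-2\kappa}(1-e_s)\big)G(x),\qquad G(sx)\tau(s)=(2e_s-1)G(x),
\end{equation}
where $G$ is holomorphic and invertible. Every wavefunction $F$ is continuous on $\cC'$, the function $e_sF$ is analytic across the wall of $s$, and $F=e_sF$ on this wall.
\end{Lemma}

\begin{proof}
The residue $\kappa(\tau(s)-I)$ has eigenvalues among $0$ and $-2\kappa$, which do not differ by a nonzero integer. So there is a unique solution $z^{\kappa(\tau(s)-I)}G_0(x)$ with $G_0$ holomorphic and equal to $I$ at the given point (compare \cite[Section~5]{Dunkl1}). If $L(x)$ solves \eqref{sys}, so does $L(sx)\tau(s)$. Hence uniqueness gives $G_0(sx)\tau(s)=\tau(s)G_0(x)$. Write $L=Qz^{\kappa(\tau(s)-I)}G_0$ with $Q$ constant. Then \eqref{local} holds with $G=QG_0$ and $e_s=\frac12Q(I+\tau(s))Q^{-1}$.

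Continue $L$ to $s\cC$ through $\operatorname{Im}z>0$. From \eqref{local},
\begin{equation}\label{mono}
L(x)\tau(s)=v^{-1}T_sL(sx),\qquad x\in s\cC,
\end{equation}
with $T_s=ve_s-v^{-1}(1-e_s)$. Thus $e_s$ does not depend on the chosen point. The operators $v^{-1}T_s$ are the monodromy operators of the standard generators of the braid group of $W$ \cite{Brieskorn}, so they satisfy the braid relations.

If $f$ is symmetric, then $(1-e_s)Gf$ is odd in $z$. Hence $F=e_sGf+z^{1-2\kappa}b$ with $b$ holomorphic and $e_sb=0$. This proves the last sentence.
\end{proof}

The Dunkl operators are $\cD_\xi=\partial_\xi+\kappa\sum_\alpha\frac{\ip\alpha\xi}{\ip\alpha x}(1-s_\alpha)$. For an invariant polynomial $p$ let $\cL_p$ be the differential operator which agrees with $p(\cD)$ on invariant functions. For $p=|x|^2$ it is
\[
\cL:=\sum_{i=1}^n\partial_i^2+2\kappa\sum_{\alpha\in R_+}\frac{\partial_\alpha}{\ip\alpha x}.
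\]
Define commuting operators $\nabla_\xi$ by $\partial_\xi(Lf)=L\nabla_\xi f$, and let $W$ act by $(wf)(x)=\tau(w)f(w^{-1}x)$. Substituting $\nabla_\xi$ for $\partial_\xi$ in the Dunkl operator gives
\begin{equation}\label{dunkl}
\cD_\xi f(x)=\partial_\xi f(x)+B_\xi(x)f(x)+\kappa\sum_{\alpha\in R_+}\ip\alpha\xi\,\tau(s_\alpha)\frac{f(x)-f(s_\alpha x)}{\ip\alpha x},
\end{equation}
which preserves holomorphic maps. For symmetric $f$ we have $\cL_p(Lf)=L\,p(\cD)f$. So each $\cL_p$ preserves the space of wavefunctions.

\subsection{Polynomial wavefunctions}

Let $\cE$ be the Euler operator in the variable $x'$. Suppose $f$ is homogeneous of degree $d$ in $x'$, with values in an irreducible summand $\sigma$ of $\tau$. Then
\begin{equation}\label{euler}
\cE(Lf)=L\big(d+\kappa(c_\sigma-\nu)+B_{x'}(x)\big)f.
\end{equation}
In this subsection let $n=k\ge2$. Call the system \emph{algebraic} if $B$ is polynomial and $\cE$ acts locally finitely on
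\[
\cR:=\{Lf\colon f\text{ a symmetric polynomial}\}.
\]
Systems with $B=0$ are algebraic. The space $\cR$ is stable under $\cE$, under each $\cL_p$, and under multiplication by invariant polynomials.

Suppose $Lf$ is a generalized eigenvector of $\cE$ with eigenvalue $\gamma$. Applying \eqref{euler} to the lowest homogeneous term of $f$ shows that $\gamma=d+\kappa(c_\sigma-\nu)$, with $d$ the degree of this term and $\sigma$ as in Lemma~\ref{expo}. Thus the eigenvalues form a discrete set of real numbers greater than $\gamma_0$. For fixed $\gamma$ the degree $d$ is bounded, so the generalized eigenspaces are finite-dimensional.

\begin{Lemma}\label{PKZ}
There is an algebraic system with $U\cong\cH$.
\end{Lemma}

\begin{proof}
We use two facts from \cite[Sections~2 and~5]{GGOR}. The category $\mathcal O$ of the rational Cherednik algebra has a projective object $P_{\rm KZ}$ whose monodromy module is the regular module of $\cH$. Every projective object is filtered by standard modules. It follows that $P_{\rm KZ}\cong\mathbb C[V]\otimes V_\tau$ as a module over $\mathbb C[V]\rtimes W$, for some $\tau$. The action of $\cD_\xi$ and the operator \eqref{dunkl} with $B=0$ have the same commutators with polynomials. Their difference is therefore a polynomial matrix $B_\xi$. Up to a constant, $\cE$ corresponds to the grading element of the Cherednik algebra, which acts locally finitely in $\mathcal O$.
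\end{proof}

\section{Bounds}\label{s:bds}

For $x\in\cC$ define
\[
z(x):=\min_{\alpha\in R_+}\ip\alpha x,\qquad \Lambda(x):=\bigg(\frac{\Delta(x)}{z(x)}\bigg)^{-\kappa},
\]
with $z=\Lambda=1$ if $W$ is trivial. The function $\Lambda$ extends to a positive continuous function on $\cC'$. For $k\ge1$ it is homogeneous of degree $\gamma_0$ in $x'$. Let $\delta(x)$ be the smaller of $1$ and the distance from $x$ to the corners. Near a point with stabilizer $W_I$, the functions $z$, $\Lambda$, $\delta$ are comparable with those of $W_I$.

By Chevalley's theorem the symmetric polynomials have a basis $f_1,\dots,f_m$ over the invariants, where $m=\dim V_\tau$. We choose $f_j$ to depend only on $x'$, to be homogeneous of degree $d_j$, and to take values in one irreducible summand $\sigma_j$. Every symmetric holomorphic map is a unique combination of the $f_j$ with invariant holomorphic coefficients.

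\begin{Proposition}\label{bound}
Every wavefunction satisfies $|F|\le c\Lambda\delta^{\varepsilon_0}$ near each point of $\overline\cC\cap\Omega$.
\end{Proposition}

\begin{proof}
Use induction on the rank. By locality we may assume that the point is $0$ and is fixed by $W$. For $k\le1$ apply Lemma~\ref{wall}.

Let $k\ge2$. It suffices to bound the row $\mathbf F=(Lf_1,\dots,Lf_m)$. By \eqref{euler}, $\cE\mathbf F=\mathbf FA(x)$ for a holomorphic matrix $A$. The map $B_{x'}f_j$ vanishes at $0$ to order greater than $d_j$, so its coefficient on $f_i$ vanishes at $0$ unless $d_i>d_j$. Hence $A(0)$ is triangular, with eigenvalues $d_j+\kappa(c_{\sigma_j}-\nu)$. These exceed $\gamma_0+\varepsilon_0$ by Lemma~\ref{expo}. For a suitable Hermitian norm, $\cE|\mathbf F|^2\ge2(\gamma_0+\varepsilon_0)|\mathbf F|^2$ on a set $|x'|,|x''|\le r_0$. Therefore
\[
|\mathbf F(tx'+x'')|\le t^{\gamma_0+\varepsilon_0}|\mathbf F(x'+x'')|,\qquad 0<t\le1.
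\]
On the compact set $|x'|=r_0$, $|x''|\le r_0$ all stabilizers have smaller rank, so the bound holds there. It extends to $|x'|<r_0$, because near $0$ the function $\Lambda\delta^{\varepsilon_0}$ is homogeneous of degree $\gamma_0+\varepsilon_0$ in $x'$.
\end{proof}

\section{The collision product}\label{s:proc}

The radial Dunkl process is the solution in $\overline\cC$ of
\[
\mathrm dX_t=\mathrm db_t+\kappa\sum_{\alpha\in R_+}\frac{\alpha}{\ip\alpha{X_t}}\dd t,
\]
where $b$ is a Brownian motion. A strong solution exists for all $\kappa>0$ and is pathwise unique \cite{CL,Demni}. It spends zero time on the walls and has generator $\frac12\cL$. Let $\eta_r$ be the first time at which $|X|=r$. We need two standard properties.

\medskip\noindent\emph{Localization.} Take a closed ball centered at a point with stabilizer $W_I$, and meeting only the mirrors of $W_I$. On it the drifts for $W$ and $W_I$ differ by $\nabla\log g$, where $g$ is positive, smooth and $W_I$-invariant. By Girsanov's theorem the two laws, up to the exit time from the ball, have relative density
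\[
\frac{g(X_t)}{g(X_0)}\exp\bigg({-}\int_0^t\frac{\cL^Ig}{2g}(X_u)\dd u\bigg),
\]
where $\cL^I$ is the operator $\cL$ of $W_I$. For bounded times this density is bounded above and below.

\medskip\noindent\emph{Skew product.} The components $X'$ and $X''$ are independent, $X''$ is a Brownian motion, and $|X'|$ is a Bessel process of dimension $k+2\kappa\nu$. For $k\ge2$ this dimension exceeds two, so $X'$ does not reach $0$. In that case let $Y$ be $X'$ parametrized by the clock $\vartheta_t=\int_0^t|X'_u|^{-2}\dd u$. The law of $Y$ is invariant under dilations. On the span of the roots its generator is
\begin{equation}\label{polar}
\tfrac12|x|^2\cL=\tfrac12\big((\cE+a)^2-a^2+\cL_{\rm sph}\big),\qquad a:=\kappa\nu+\tfrac{k-2}2,
\end{equation}
where $\cL_{\rm sph}$ acts in the angular variable. Thus $\log|Y|$ is a Brownian motion with drift $a$, independent of $Y/|Y|$. (The transition function factors on the functions $|x|^{\ii u}p(x/|x|)$, with $p$ an invariant polynomial, and these determine it.) Note that
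\begin{equation}\label{subcrit}
\gamma_0+a=\kappa+\tfrac{k-2}2>0 .
\end{equation}

These two properties show that a path started in $\cC'$ never reaches a corner. By continuity it passes from one wall to a different wall only finitely often in a bounded time.

\begin{Definition}
Let $s_1,\dots,s_m$ label the walls visited during $[0,t]$, in order and without immediate repetitions. The \emph{collision product} is $M_t:=e_{s_1}\cdots e_{s_m}\in\cH_+$. The same notation is used for the process $Y$.
\end{Definition}

Because $e_s^2=e_s$, the product for $[0,t+u]$ is the product for $[0,t]$ times the product for $[t,t+u]$.

\begin{Lemma}\label{mart}
Let $F_t$, $0\le t\le T$, be a smooth path in a finite-dimensional space of wavefunctions, with $\partial_tF_t+\frac12\cL F_t=0$. Let $x\in\cC'$ and let $\rho\le T\wedge\eta_r$ be a stopping time. Suppose that $\EE_x[\|M_{\rho'}\|\Lambda(X_{\rho'})]$ is bounded as $\rho'$ ranges over the stopping times $\rho'\le\rho$. Then
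\[
\EE_x\big[M_\rho F_\rho(X_\rho)\big]=F_0(x).
\]
The same holds for $Y$ and $\rho\le T$, with $|x|^2\cL$ in place of $\cL$, if the $F_t$ are homogeneous of degree $\gamma_0$ and are wavefunctions near each point $x\neq0$.
\end{Lemma}

\begin{proof}
Put $N_t=M_tF_t(X_t)$. Consider an interval between two consecutive changes of the word $s_1\cdots s_m$. On it $M_t=M_te_{s_m}$ is constant, and the path meets only the wall of $s_m$. The function $e_{s_m}F_t$ is analytic across this wall, so It\^o's formula shows that $N$ is a local martingale on the interval. Before the first collision the same is clear. When the path reaches a new wall $s$ we have $e_sF_t=F_t$ there, so $N$ does not jump. Hence $N$ is a continuous local martingale, and $N_0=F_0(x)$.

Let $\rho_\varepsilon$ be the first time at which $\delta(X_t)\le\varepsilon$. In the region $\delta\ge\varepsilon$, $|x|\le r$, distinct walls are at a positive distance. By localization, the probability of travelling from one to another within time $t$ tends to zero with $t$, uniformly. So for each $\theta>0$ there is $\beta$ such that the duration $D$ of each such passage satisfies $\EE[e^{-\beta D}]\le\theta$, conditionally on the past. The probability of $m$ passages before $\rho\wedge\rho_\varepsilon$ is then at most $e^{\beta T}\theta^m$. Since $\|e_{s_1}\cdots e_{s_m}\|\le c^m$, the supremum of $\|M_t\|$ up to this time has all moments. Therefore $\EE_xN_{\rho\wedge\rho_\varepsilon}=F_0(x)$.

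By Proposition~\ref{bound} and the hypothesis, $N_\rho$ is integrable and $\EE_x[|N_{\rho_\varepsilon}|;\rho_\varepsilon<\rho]\le c\varepsilon^{\varepsilon_0}$. Let $\varepsilon\to0$. For $Y$, use $\delta(Y_t/|Y_t|)$ and the fact that $\sup_{t\le T}|Y_t|^{\gamma_0}$ has all moments.
\end{proof}

\section{Integrability of the collision product}\label{s:int}

Let $\widetilde\EE$ refer to a Bessel process of dimension $n+2\kappa$ (dimension $n$ if $W$ is trivial). For this process $\eta_r$ denotes the hitting time of $r$.

\begin{Theorem}\label{est}
There are constants $c$ and $c_r$ such that, for all $x\in\cC'$, $r>|x|$, finite stopping times $\rho$ and Borel functions $g\ge0$,
\begin{gather}
\EE_x\big[\|M_\rho\|\Lambda(X_\rho)\big]\le c\Lambda(x),\label{e1}\\
\EE_x\int_0^{\eta_r}\|M_t\|\frac{\Lambda(X_t)}{z(X_t)}\dd t\le c_r\Lambda(x),\label{e2}\\
\EE_x\big[\|M_{\eta_r}\|\Lambda(X_{\eta_r})g(\eta_r)\big]\le c\Lambda(x)\,\widetilde\EE_{|x|}[g(\eta_r)].\label{e3}
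\end{gather}
\end{Theorem}

The proof occupies this section and is by induction on the rank. If $k\le1$, then $M_t$ is bounded, $\Lambda=1$, and $|X|$ is the Bessel process just described. This gives \eqref{e1} and \eqref{e3}. The bound \eqref{e2} follows from $\EE_x\eta_r\le r^2$ when $k=0$. When $k=1$ it follows from $\kappa\,\EE_x\int_0^{\eta_r}z(X_t)^{-1}\dd t=\EE_xz(X_{\eta_r})-z(x)\le r$.

Now let $k\ge2$, and assume the theorem for all groups of smaller rank. The next three lemmas concern the process $Y$, so in them we take $n=k$. Put
\[
\Lambda_1(x):=\frac{|x|}{z(x)}\Lambda(x)\ge\Lambda(x).
\]

\begin{Lemma}\label{patch}
For each $T$ there is $c_T$ such that, for all $x\in\cC'$ and all stopping times $\rho\le T$,
\begin{equation}\label{finite}
\EE_x\bigg[\|M_\rho\|\Lambda(Y_\rho)+\int_0^\rho\|M_t\|\Lambda_1(Y_t)\dd t\bigg]\le c_T\Lambda(x).
\end{equation}
\end{Lemma}

\begin{proof}
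The argument is that of Khasminskii's lemma. Choose finitely many closed balls of radius less than $\frac12$, centered on the unit sphere in $\overline\cC$, each meeting only the mirrors through its center. Choose them so that the concentric balls of half the radius cover the unit sphere in $\overline\cC$. Given $x$, select a ball whose half contains $x/|x|$, dilate it by $|x|$, and let $\rho_1$ be the exit time from it.

The stabilizer of the center has smaller rank. We apply the induction hypothesis to it, using scaling and localization; when $|x|=1$ the two clocks are comparable on the ball. Then \eqref{e1} and \eqref{e2} give \eqref{finite} for $\rho\le\rho_1\wedge1$. Also \eqref{e3} gives a number $0<t_0\le1$, independent of $x$, with
\[
\EE_x\big[\|M_{\rho_1}\|\Lambda(Y_{\rho_1});\ \rho_1\le t_0\big]\le\tfrac12\Lambda(x).
\]
Repeat the construction from $Y_{\rho_1}$ to obtain $\rho_1<\rho_2<\cdots$. These times tend to infinity, because paths are continuous. By the strong Markov property $\EE_x[\|M_{\rho_m}\|\Lambda(Y_{\rho_m});\rho_m\le t_0]\le2^{-m}\Lambda(x)$. Summing the contributions of the intervals $[\rho_m,\rho_{m+1})$ proves \eqref{finite} for $T=t_0$. Iteration gives every $T$.
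\end{proof}

Fix an algebraic system and a homomorphism of its monodromy module onto a nonzero ordered module $U$. Compose the wavefunctions with this homomorphism, and keep the name $\cR$ for the resulting space of $U$-valued functions. Let $\gamma_*$ be the least eigenvalue of $\cE$ on $\cR$, and set
\[
\mu(\gamma):=\tfrac12\big((\gamma+a)^2-(\gamma_0+a)^2\big),\qquad\mu_*:=\mu(\gamma_*).
\]
By \eqref{subcrit}, $\mu$ is positive and increasing for $\gamma>\gamma_0$. In particular $\mu_*>0$. Define
\[
P_tG(x):=\EE_x[M_tG(Y_t)],\qquad \widehat F(x):=|x|^{\gamma_0}F(x/|x|).
\]
A \emph{test function} is a continuous function, homogeneous of degree $\gamma_0$, whose restriction to the unit sphere has compact support in $\cC$.

\begin{Lemma}\label{alg}
\begin{enumerate}\itemsep=0pt
\item[(i)] If $F\in\cR$ and $\beta<\mu_*$, then $|P_t\widehat F|\le ce^{-\beta t}\Lambda$. If $\cE F=\gamma F$ and $\cL F=0$, then $P_t\widehat F=e^{-\mu(\gamma)t}\widehat F$. In all cases $P_t\widehat F$ is continuous on $\cC'$.
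\item[(ii)] For every $U$-valued test function $G$ and $\varepsilon>0$ there is $F\in\cR$ with $|G-\widehat F|\le\varepsilon\Lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Theta:=\frac12|x|^2\cL-\mu(\cE)$, acting on $\cR$. By \eqref{polar} it differs from $\frac12\cL_{\rm sph}$ by a constant. Hence it commutes with $\cE$ and $\cL$, and $\frac12|x|^2\cL\widehat F=\widehat{\Theta F}$. It preserves the generalized eigenspaces of $\cE$, which are finite-dimensional. The function $\widehat F=|x|^{\gamma_0-\cE}F$ is a finite combination of elements of $\cR$ with coefficients analytic in $|x|>0$, so it is locally a wavefunction. Lemmas \ref{mart} and \ref{patch} now give
\[
P_t\widehat F=\widehat{e^{t\Theta}F}.
\]
Take a joint eigenvector of $\Theta$ and $\cE$, and apply $\cL$ as long as the result is nonzero. This stops, because each step lowers the degree by two. We reach a function killed by $\cL$, homogeneous of some degree $\gamma\ge\gamma_*$, with the same eigenvalue for $\Theta$. That eigenvalue is $-\mu(\gamma)\le-\mu_*$. Together with Proposition~\ref{bound} this proves (i).

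A symmetric polynomial can take any value at a given point of $\cC$. So the values of the elements of $\cR$ at such a point fill $U$. By a partition of unity, $G=\sum_jg_jF_j$ on the unit sphere, with $F_j\in\cR$ and $g_j$ continuous up to the boundary. The invariant polynomials separate the points of $\overline\cC$, so they approximate each $g_j$ uniformly. Since $|F_j|\le c\Lambda$ on the sphere, (ii) follows.
\end{proof}

For $\beta\ge0$ and a function $g\ge0$ write
\[
I_T(g):=\EE_x\int_0^Te^{\beta t}\|M_t\|_U\,g(Y_t)\dd t .
\]

\begin{Lemma}\label{res}
\begin{enumerate}\itemsep=0pt
\item[(i)] There are a constant $c$ and a scalar test function $\chi\ge0$ such that
\[
I_T(\Lambda_1)\le c\Lambda(x)+I_T(\chi)
\]
for all $x\in\cC'$, $0\le\beta\le\mu_*$ and $T\in\{1,2,\dots,\infty\}$.
\item[(ii)] If $0\le\beta<\mu_*$, then $I_\infty(\Lambda_1)\le c_\beta\Lambda(x)$.
\end{enumerate}
\end{Lemma}

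\begin{proof}
Let $T$ be finite, so that $I_T(\Lambda_1)<\infty$ by Lemma~\ref{patch}. For $j\ge1$ and $j-1\le u\le j$, the Markov property at time $u$ and \eqref{finite} give
\[
\EE_x\int_j^{j+1}e^{\beta t}\|M_t\|_U\Lambda_1(Y_t)\dd t\le c\,e^{\beta u}\,\EE_x\big[\|M_u\|_U\Lambda(Y_u)\big].
\]
Integrate over $u$ and sum over $j<T$. This yields $I_T(\Lambda_1)\le c_1\Lambda(x)+c_1I_T(\Lambda)$. The ratio $\Lambda_1/\Lambda$ tends to infinity at the boundary of $\cC$ on the sphere, so there is a test function $\chi\ge0$ with $2c_1\Lambda\le\Lambda_1+\chi$. Substituting and absorbing $\frac12I_T(\Lambda_1)$ proves (i). The case $T=\infty$ follows by monotone convergence.

Let $u_1,\dots,u_m$ be the basis of $U$. The matrix of $M_t$ is nonnegative, and therefore
\[
\EE_x\big[\|M_t\|_U\,\chi(Y_t)\big]=\sum_{j=1}^m|P_t(\chi u_j)(x)| .
\]
By Lemma~\ref{alg}(ii) choose $F_j\in\cR$ with $|\chi u_j-\widehat F_j|\le\Lambda/(2m)$. Apply Lemma~\ref{alg}(i) with an exponent between $\beta$ and $\mu_*$. We obtain $I_T(\chi)\le c\Lambda(x)+\frac12I_T(\Lambda)$, with $c$ independent of $T$. Insert this in (i), absorb the last term, and let $T\to\infty$.
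\end{proof}

We can now finish the induction. Take $U=\cH$, as Lemma~\ref{PKZ} allows, and $\beta=0$. In the original clock, Lemma~\ref{res}(ii) reads
\[
\EE_x\int_0^\infty\|M_t\|\frac{\Lambda(X_t)}{z(X_t)|X'_t|}\dd t\le c\Lambda(x),
\]
and this implies \eqref{e2}.

For \eqref{e1}, condition on $X''$, so that $\rho$ becomes a stopping time of $Y$. For $j\ge1$ and $j-1\le u\le j$, the Markov property and \eqref{finite} give
\[
\EE_x\big[\|M_\rho\|\Lambda(Y_\rho);\ j\le\rho<j+1\big]\le c\,\EE_x\big[\|M_u\|\Lambda(Y_u)\big].
\]
Integrate over $u$, sum over $j$, and use \eqref{finite} for $\rho<1$. The total is at most $c\Lambda(x)+cI_\infty(\Lambda)\le c\Lambda(x)$.

For \eqref{e3} write $\omega_u=Y_u/|Y_u|$. We have $\EE_x|Y_u|^{\gamma_0}=|x'|^{\gamma_0}e^{a_1u}$ with $a_1=\frac12\gamma_0^2+a\gamma_0$. The product $M_u$ depends only on $\omega$, which is independent of $|Y|$. So \eqref{e1} gives
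\[
\EE_x\big[\|M_u\|\Lambda(\omega_u)\big]\le ce^{-a_1u}\Lambda(\omega_0)\qquad\text{for each fixed }u.
\]
Both $\eta_r$ and $\vartheta_{\eta_r}$ are functions of $|Y|$ and $X''$. Conditioning on these bounds the left side of \eqref{e3} by
\[
c\Lambda(x)\,\EE_x\Big[\big(|X'_{\eta_r}|/|x'|\big)^{\gamma_0}e^{-a_1\vartheta_{\eta_r}}g(\eta_r)\Big].
\]
The factor in front of $g$ is the Cameron--Martin density which changes the drift of $\log|Y|$ from $a$ to $a+\gamma_0$. By \eqref{subcrit}, under the new law $|X'|$ is a Bessel process of dimension $k+2\kappa$, and $|X|$ is one of dimension $n+2\kappa$. This proves \eqref{e3} and completes the proof of Theorem~\ref{est}. Lemmas \ref{patch}--\ref{res} now hold for every group of rank at least two.

\section{The collision formula on the torus}\label{s:tor}

Let $\tau$ be an irreducible representation of $\mathcal S_N$, $N\ge3$, and let $\gamma_\tau:=c_\tau/N$. The system studied in \cite{Dunkl1} is
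\begin{equation}\label{dsys}
\frac{\partial L}{\partial x_i}=\kappa L\bigg\{\sum_{j\ne i}\frac{\tau((i,j))}{x_i-x_j}-\frac{\gamma_\tau}{x_i}I\bigg\},\qquad1\le i\le N .
\end{equation}
Put $x_j=e^{\ii\theta_j}$, and take an invertible solution on the alcove $\theta_1<\dots<\theta_N<\theta_1+2\pi$. It is invariant under simultaneous translation of the $\theta_j$. The matrix $\widetilde L=\psi_0^{-1}L$ satisfies
\[
\frac{\partial\widetilde L}{\partial\theta_i}=\kappa\widetilde L\bigg\{\frac12\sum_{j\ne i}\cot\frac{\theta_i-\theta_j}2\big(\tau((i,j))-I\big)+\frac\ii2\sum_{j\ne i}\tau((i,j))-\ii\gamma_\tau I\bigg\}.
\]
Near each point of the closed alcove this is a KZ system for the stabilizer of that point. So Lemma~\ref{wall} attaches an idempotent matrix to each of the $N$ faces. Let $M_t$ be the product of these matrices along the collisions of circular Dyson Brownian motion \cite{CL},
\[
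\mathrm d\theta_i=\mathrm db_i+\frac\kappa2\sum_{j\ne i}\cot\frac{\theta_i-\theta_j}2\dd t .
\]
The generator of this process is $-\frac12\psi_0^{-1}(H_{\rm CS}-E_0)\psi_0$, where
\[
H_{\rm CS}=-\sum_i\frac{\partial^2}{\partial\theta_i^2}+\frac12\sum_{i<j}\frac{\kappa(\kappa-1)}{\sin^2\frac12(\theta_i-\theta_j)},\qquad E_0=\frac{\kappa^2N(N^2-1)}{12}.
\]
Let $\mathcal U_i$ be the vector-valued Cherednik--Dunkl operators of \cite{Dunkl1}, and $\mathcal U:=\sum_i(\mathcal U_i-1-\kappa\gamma_\tau)^2$. This operator acts locally finitely on the symmetric $V_\tau$-valued Laurent polynomials. For such a polynomial $p$, it is proved in \cite[Section~3]{Dunkl2} that $H_{\rm CS}(Lp)=L\,\mathcal Up$.

\begin{Theorem}\label{torus}
Let $0<\kappa<\frac12$. For every $\tau$, every symmetric $V_\tau$-valued Laurent polynomial $p$, and every starting point $\theta$ in the alcove,
\[
\EE_\theta\big[M_t\,(\psi_0^{-1}Lp)(\theta(t))\big]=\big(\psi_0^{-1}L\,e^{-t(\mathcal U-E_0)/2}p\big)(\theta),
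\]
and the expectation converges absolutely. In particular, if $p$ is a symmetric vector-valued Jack polynomial with $\mathcal Up=Ep$, then $\psi_0^{-1}Lp$ is an eigenfunction with eigenvalue $e^{-t(E-E_0)/2}$.
\end{Theorem}

\begin{proof}
Use the majorant $\Lambda=\psi_0^{-1}\min_{i<j}|x_i-x_j|^\kappa$. Near each point it is comparable with the majorant of the stabilizer. Localization compares the process with the radial Dunkl process of the stabilizer. The closed alcove is compact modulo translation. So the proof of Lemma~\ref{patch}, with translations in place of dilations, deduces from Theorem~\ref{est} that
\[
\EE_\theta\big[\|M_\rho\|\Lambda(\theta(\rho))\big]\le c_t\Lambda(\theta)
\]
for all stopping times $\rho\le t$; here $\|\cdot\|$ is the operator norm. The functions $F_u=\widetilde L\,e^{-(t-u)(\mathcal U-E_0)/2}p$ are locally wavefunctions, are periodic under translation, and solve the backward equation. The proof of Lemma~\ref{mart} applies to them without change.
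\end{proof}

The commutation relations which determine the matrix $H$ in \cite{Dunkl1} imply that the $N$ idempotents are self-adjoint for $H$. For $0<\kappa<1/h_\tau$ the matrix $M_t$ is therefore a product of orthogonal projections. Theorem~\ref{torus} does not need this restriction.

\section{Positive solutions of the Bessel system}\label{s:bes}

Fix $\lambda\in\cC$. The \emph{Bessel system} is
\begin{equation}\label{bessel}
\cL_p\Psi=p(\lambda)\Psi\qquad\text{for all invariant polynomials }p.
\end{equation}
We use two facts from \cite{Opdam1}, valid for all $\kappa$. The solutions on $\cC$ form a space of dimension $\#W$. Multiplication by $\Delta^{1-2\kappa}$ takes the solutions for the parameter $1-\kappa$ to the solutions for $\kappa$.

Let $\tau$ be the regular representation, with basis $\epsilon_y$ and $\tau(w)\epsilon_y=\epsilon_{wy}$. Set $B_\xi\epsilon_y=\ip\xi{y\lambda}\epsilon_y$. Then \eqref{sys} is the eigenvalue problem for the Dunkl operators, written as a first-order system, and it is integrable. The constant $\mathbf 1=\sum_y\epsilon_y$ is symmetric, and $p(\cD)\mathbf 1=p(\lambda)\mathbf 1$ by \eqref{dunkl}. Hence the coordinates of
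\[
\Phi:=L\mathbf 1
\]
solve \eqref{bessel}.

Let $\mathcal T$ be the set of $x\in V_{\mathbb C}$ with $\Delta(x)\ne0$ and $\operatorname{Re}x\in\overline\cC$. It is star-shaped about each point of $\cC$, so $L$ and $\Delta^\kappa$ have unique continuations to it. The next lemma uses the standard method of Levinson, as in \cite{RdJ}.

\begin{Lemma}\label{asy}
For every real $\kappa$ and $y\in W$ there is a unique solution $\Psi_y$ of \eqref{bessel} such that
\[
\Delta(x)^\kappa\Psi_y(x)-e^{\ip x{y\lambda}}\to0\qquad\text{as }x\to\infty\text{ along each ray in }\ii\cC.
\]
These solutions form a basis and depend continuously on $\kappa$. For $0<\kappa<\frac12$ the module $U$ can be identified with $\cH$ so that
\begin{equation}\label{Phi}
\Phi=\sum_{y\in W}\Psi_yT_y=\sum_{w\in W}\Phi_wC_w,
\end{equation}
with $\Phi_w$ as in \eqref{i2}. Moreover $\Delta(x)^\kappa e^{-\ip x\lambda}\Phi(x)\to1$ as $x\to\infty$ in any closed cone contained in $\cC\cup\{0\}$.
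\end{Lemma}

\begin{proof}
Let $K=\Delta^\kappa L$ and $A=\kappa\sum_\alpha\tau(s_\alpha)$. For $x\in\mathcal T$,
\[
\partial_tK(tx)=K(tx)\big(B_x+t^{-1}A\big).
\]
The matrix $B_x$ is diagonal, with entries $u_y=\ip x{y\lambda}$, and $u_y-u_{s_\alpha y}=2\ip\alpha x\ip\alpha{y\lambda}\ne0$. So there is a matrix $Q(x)$, continuous in $x$ and $\kappa$, with $QB_x-B_xQ=A$. For large $t$, the matrix $e^{-tu_1}K(tx)(I+t^{-1}Q)$ satisfies an equation with coefficient $B_x-u_1I+O(t^{-2})$. Since $\operatorname{Re}(u_y-u_1)\le0$, this matrix is bounded, by Gronwall's inequality. Its columns $\phi_y$ therefore satisfy
\[
\partial_t\phi_y=(u_y-u_1)\phi_y+O\big(t^{-2}\big),
\]
locally uniformly in $x$ and $\kappa$.

It follows that $u(x):=\lim_{t\to\infty}e^{-tu_1}K(tx)\epsilon_1$ exists and is continuous on $\mathcal T$. If $\operatorname{Re}x\in\cC$, the other columns tend to zero. The derivative of $e^{-tu_1}K(tx)\epsilon_1$ with respect to $x$ in the direction $\xi$ is
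\[
\kappa\sum_\alpha\frac{\ip\alpha\xi}{\ip\alpha x}e^{-tu_1}K(tx)\epsilon_{s_\alpha},
\]
which then tends to zero too. Hence $u(x)=u$ is constant on $\mathcal T$.

On $\ii\cC$ the matrices $K(x)$ and $K(y^{-1}x)\tau(y)^{-1}$ solve the same system. So $K(x)\tau(y)=b_yK(y^{-1}x)$ with $b_y$ constant, and
\[
\lim_{t\to\infty}e^{-tu_y}K(tx)\epsilon_y=b_yu,\qquad x\in\ii\cC .
\]
Since $\operatorname{tr}A=0$, the determinant of $K(tx)e^{-tB_x}$ does not depend on $t$. Therefore the vectors $b_yu$ form a basis of $U$. Define $\Psi_y$ by $\Phi=\sum_y\Psi_y\,b_yu$. These functions have the stated asymptotics and are continuous in $\kappa$. On a generic ray the frequencies $u_y$ are distinct, so no nontrivial combination of the exponentials tends to zero. This gives linear independence and uniqueness.

Let $0<\kappa<\frac12$. The set of $x$ with $\Delta(x)\ne0$, $\operatorname{Re}x\in\overline\cC\cup s\overline\cC$ and $\operatorname{Im}\ip{\alpha_s}x>0$ is star-shaped. So \eqref{mono} continues to the points of $\mathcal T\cap\ii V$ with $\operatorname{Im}\ip{\alpha_s}x>0$. At these points $\Delta(x)^\kappa=v\Delta(sx)^\kappa$, and thus $K(x)\tau(s)=T_sK(sx)$. Applying this along a reduced word for $y$ gives $b_y=T_y$. Identify $T_yu$ with $T_y$. The second equality in \eqref{Phi} is \eqref{KL2}. The last assertion restates the limits found for $\operatorname{Re}x\in\cC$.
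\end{proof}

\begin{Lemma}\label{growth}
For each $\varepsilon>0$ there is $c$ with $\|\Phi(x)\|\le c\Lambda(x)e^{\ip x\lambda+\varepsilon|x|}$ for all $x\in\cC'$, $|x|\ge1$.
\end{Lemma}

\begin{proof}
For $t\ge1$ we have $L(tx)=L(x)G_t(x)$, where $G_1=I$ and $\partial_tG_t=G_t\big(B_x+t^{-1}(A-\kappa\nu I)\big)$. The map $f=G_t(\cdot)\mathbf 1$ is entire and symmetric. The Hermitian matrix $A-\kappa\nu I$ is negative semidefinite, so
\[
|f(x)|\le c\exp\Big((t-1)\max_{y\in W}\operatorname{Re}\ip x{y\lambda}\Big),\qquad x\in V_{\mathbb C}.
\]
Write $f=\sum_jg_jf_j$ as in Section~\ref{s:bds}, and let $D=\det(f_1,\dots,f_m)$. By Cramer's rule $Dg_j$ is a combination of the components of $f$ with fixed polynomial coefficients. For a fixed nonzero polynomial $D$, an entire function $g$ satisfies $|g(x)|\le c_\varepsilon\max_{|\xi-x|\le\varepsilon}|D(\xi)g(\xi)|$. Hence $|g_j(x)|\le c_\varepsilon e^{t(\ip x\lambda+\varepsilon|\lambda|)}$ for $x\in\overline\cC$, $|x|=1$. Now $\Phi(tx)=\sum_jg_j(x)L(x)f_j(x)$, and $\|Lf_j\|\le c\Lambda$ on the unit sphere. Since $\Lambda$ is homogeneous and $\varepsilon$ is arbitrary, the lemma follows.
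\end{proof}

Let $\iota\colon\cH\to\mathbb C$ be the homomorphism with $\iota(e_s)=1$, and set $J:=\iota(\Phi)$. If $E_\kappa$ is the Dunkl kernel, the row $(E_\kappa(x,y\lambda))_{y\in W}$ solves \eqref{sys}. So it equals $\varphi L(x)$ for a linear form $\varphi$. This row is analytic on the walls, so $\varphi e_s=\varphi$ by \eqref{local}, and $\varphi$ is a multiple of $\iota$. Thus $J$ is a multiple of the generalized Bessel function $\sum_yE_\kappa(x,y\lambda)$, and the multiple is positive by Lemma~\ref{asy}.

By \cite{Rosler}, $J$ is the Laplace transform of a positive measure on the convex hull of $W\lambda$. In particular $J>0$ and $\nabla\log J$ is bounded. The \emph{radial Dunkl process with drift $\lambda$} is obtained by adding $\nabla\log J$ to the drift of $X$. Its law $\mathbb P^\lambda_x$ has density $e^{-|\lambda|^2t/2}J(X_t)/J(x)$ with respect to $\mathbb P_x$ up to time $t$.

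\begin{Theorem}\label{collision}
Let $0<\kappa<\frac12$ and $x,\lambda\in\cC$. Almost surely the process with drift $\lambda$ has no collisions after some finite time. The total product $M_\infty$ is integrable, and
\[
\EE^\lambda_x[M_\infty]=\frac{\Phi(x)}{J(x)}=\sum_{w\in W}\frac{\Phi_w(x)}{J(x)}C_w .
\]
\end{Theorem}

\begin{proof}
Put $N_t=M_t\Phi(X_t)/J(X_t)$, and let $\rho\le\eta_r$ be a stopping time. Apply Lemma~\ref{mart} to $F_t=e^{-|\lambda|^2t/2}\Phi$ at the time $\rho\wedge T$. By \eqref{e1} the event $\rho>T$ contributes $O(e^{-|\lambda|^2T/2})$. Letting $T\to\infty$ gives
\begin{equation}\label{stop}
\EE_x^\lambda[N_\rho]=\Phi(x)/J(x).
\end{equation}

Choose an open cone $\mathcal K$ containing $\lambda$, with closure in $\cC\cup\{0\}$. There is $\varepsilon>0$, with $3\varepsilon<|\lambda|$, such that $\ip\xi\lambda\le(|\lambda|-3\varepsilon)|\xi|$ for $\xi\notin\mathcal K$. For an integer $m>|x|$ let $\rho_m$ be the first time $t\ge\eta_m$ with $X_t\notin\mathcal K$. For $j\ge m$ use Lemma~\ref{growth}, then \eqref{e1} after the time $\eta_j$, and then \eqref{e3}:
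\begin{align*}
\EE^\lambda_x\big[\|N_{\rho_m}\|;\ \eta_j\le\rho_m<\eta_{j+1}\big]
&\le ce^{(|\lambda|-2\varepsilon)j}\,\EE_x\big[e^{-|\lambda|^2\eta_j/2}\|M_{\eta_j}\|\Lambda(X_{\eta_j})\big]\\
&\le ce^{(|\lambda|-2\varepsilon)j}\,\widetilde\EE_{|x|}\big[e^{-|\lambda|^2\eta_j/2}\big]\le ce^{-\varepsilon j}.
\end{align*}
The constants may depend on $x$. The last step holds because the Laplace transform of a Bessel hitting time is a ratio of modified Bessel functions, of size $e^{-|\lambda|j}$ times a power of $j$. Summing over $j$,
\begin{equation}\label{tail}
\EE^\lambda_x\big[\|N_{\rho_m}\|;\ \rho_m<\infty\big]\le ce^{-\varepsilon m}.
\end{equation}
Since $\iota(N_t)=1$, the norm $\|N_t\|$ is bounded below. So the increasing events $\{\rho_m=\infty\}$ have probability tending to one. On such an event there is no collision after $\eta_m$.

Now take $\rho=\rho_m\wedge\eta_r$ in \eqref{stop}, with $r>m$:
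\[
\frac{\Phi(x)}{J(x)}=\EE^\lambda_x[N_{\rho_m};\ \rho_m\le\eta_r]+\EE^\lambda_x\bigg[M_{\eta_m}\frac{\Phi(X_{\eta_r})}{J(X_{\eta_r})};\ \rho_m>\eta_r\bigg].
\]
The variable $M_{\eta_m}$ is integrable by \eqref{e1}, because $\Lambda$ is bounded below on spheres. By Lemma~\ref{asy}, $\Phi/J\to1$ at infinity in $\mathcal K$. As $r\to\infty$, the second term therefore tends to $\EE^\lambda_x[M_\infty;\rho_m=\infty]$. Finally let $m\to\infty$, using \eqref{tail} and monotone convergence in $\cH_+$.
\end{proof}

\begin{Theorem}\label{main}
Let $W$ be a finite reflection group, $0\le\kappa\le1$, $v=e^{\ii\pi\kappa}$ and $\lambda\in\cC$. The functions
\[
\Phi_w=\sum_{y\ge w}(-v)^{\ell(w)-\ell(y)}P_{w_0y,w_0w}\big(v^2\big)\Psi_y,\qquad w\in W,
\]
form a basis of the solutions of the Bessel system \eqref{bessel}, and each of them is real and strictly positive on $\cC$.
\end{Theorem}

\begin{proof}
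They form a basis because the transition matrix from the $\Psi_y$ is unitriangular. For $0<\kappa<\frac12$ they are nonnegative, by Theorem~\ref{collision} and $M_\infty\in\cH_+$.

Let $\frac12<\kappa<1$, and mark by a prime the objects belonging to $\kappa'=1-\kappa$. Then $v'=-v^{-1}$, and $\Psi_y=\Delta^{1-2\kappa}\Psi'_y$ by the uniqueness in Lemma~\ref{asy}. For $h\in\cH'$ let $\varphi(h)$ be the coefficient of $C_{w_0}$ in $h$. This is also the coefficient of $T_1$ in $T_{w_0}h$. The coefficient of $T_1$ in $T_uT_y$ is $\delta_{uy,1}$, and $T_{w_0}T_{u^{-1}}^{-1}=T_{w_0u}$. So the second formula in \eqref{KL1} gives
\[
\varphi\big(C_{w_0w^{-1}}T_y\big)=(v')^{\ell(y)-\ell(w)}P_{w_0y^{-1},w_0w^{-1}}\big((v')^{-2}\big)=(-v)^{\ell(w)-\ell(y)}P_{w_0y,w_0w}\big(v^2\big).
\]
Here we used the invariance of the polynomials under inversion and under conjugation by $w_0$. By \eqref{Phi} and Theorem~\ref{collision}, for the parameter $\kappa'$,
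\[
\Phi_w=\Delta^{1-2\kappa}\varphi\big(C_{w_0w^{-1}}\Phi'\big)=\Delta^{1-2\kappa}J'\,\EE^\lambda_x\big[\varphi\big(C_{w_0w^{-1}}M'_\infty\big)\big].
\]
This is nonnegative, because right multiplication by each $e'_s$ preserves $\cH'_+$.

By continuity $\Phi_w\ge0$ also for $\kappa=0,\frac12,1$. In every case $\Phi_w$ is a nonzero, nonnegative solution of the elliptic equation $\cL\Phi_w=|\lambda|^2\Phi_w$ on the connected set $\cC$. The strong maximum principle shows that it is strictly positive.
\end{proof}

For one value of the parameter, Theorem~\ref{collision} gives a probability distribution. Let $W=\mathcal S_N$ and $\kappa=\frac13$, so that $e_s=C_s$. Map $\cH$ onto the Temperley--Lieb algebra with loop value one, sending $e_s$ to the diagram with one cup and one cap. Then $C_w$ goes to zero unless $w$ avoids the pattern $321$, and the remaining $C_w$ go to the distinct planar diagrams $D_w$ \cite{FG}. The image of $M_\infty$ is a single diagram.

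\begin{Corollary}
Run Dyson Brownian motion with $\beta=\frac23$ and drift $\lambda$ from $x$. For each letter of its collision word draw a cup and a cap between the two particles concerned, and erase the closed loops. The resulting diagram equals $D_w$ with probability $\Phi_w(x)/J(x)$.
\end{Corollary}

\section{Homogeneous solutions and cells}\label{s:cell}

Let $n=k\ge2$, and let $U$ be a nonzero connected ordered module. As in Section~\ref{s:int}, choose an algebraic system whose monodromy module maps onto $U$, and form the space $\cR$ of $U$-valued polynomial wavefunctions. Such a system exists: take a direct sum of copies of the one in Lemma~\ref{PKZ}.

\begin{Lemma}\label{irr}
If $G\ne0$ is a test function with nonnegative coordinates, then every coordinate of $P_1G$ is continuous and strictly positive on $\cC$.
\end{Lemma}

\begin{proof}
Continuity follows from Lemmas \ref{alg} and \ref{patch}. Suppose the $j$-th coordinate of $G$ is positive on an open cone. Given $i$, choose a word without immediate repetitions such that $e_{s_1}\cdots e_{s_m}$ has a positive $(i,j)$ entry. By localization, inside $\cC$ the process is equivalent to a time-changed Brownian motion. Near a single wall, one coordinate is replaced by a Bessel process of dimension $1+2\kappa<2$, which can reach $0$ and return in an arbitrarily short time. By the Markov property there is a positive probability that $Y$ visits exactly the walls $s_1,\dots,s_m$ during $[0,1]$ and ends in the cone.
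\end{proof}

\begin{Theorem}\label{PF}
The elements of $\cR$ which are homogeneous of the least degree $\gamma_*$ are the multiples of one function $Z$, all of whose coordinates are strictly positive on $\cC$. It satisfies $\cL_pZ=0$ for every invariant polynomial $p$ with $p(0)=0$. Every homogeneous $Z'\in\cR$ with $\cL Z'=0$ and nonnegative coordinates is a multiple of $Z$. Up to a positive factor, $Z$ depends only on the ordered module $U$.
\end{Theorem}

\begin{proof}
Let $F\in\cR$ be homogeneous of degree $\gamma_*$. For $p$ homogeneous of positive degree, $\cL_p$ lowers degrees, so $\cL_pF=0$. By Lemma~\ref{alg}, the real and imaginary parts of $\widehat F$ belong to the space $\mathcal G$ of real continuous functions $G$, homogeneous of degree $\gamma_0$, with
\[
|G|\le c\Lambda,\qquad P_tG=e^{-\mu_*t}G\quad\text{for all }t.
\]
In particular $\mathcal G\ne0$. Fix a point $x\in\cC$ at which some element of $\mathcal G$ is nonzero. Then $I_\infty(\Lambda)\ge c/(\mu_*-\beta)$ with $c>0$. Together with Lemma~\ref{res} this gives
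\begin{equation}\label{blow}
I_\infty(\Lambda)<\infty\ \text{ for }\beta<\mu_*,\qquad\lim_{\beta\uparrow\mu_*}I_\infty(\Lambda)=\infty,\qquad I_\infty(\chi)\ge I_\infty(\Lambda)-c.
\end{equation}

Suppose $G\in\mathcal G$ and that both its positive and negative parts $G_\pm$, taken coordinatewise, are nonzero. Put $G_1=G_++G_-$ and
\[
G_2:=P_1G_1-e^{-\mu_*}G_1=2\min(P_1G_+,P_1G_-).
\]
Each of $G_\pm$ dominates a nonzero nonnegative test function. By Lemma~\ref{irr}, every coordinate of $G_2$ is at least $c_1\chi$ for some $c_1>0$. Hence, for $\beta<\mu_*$,
\[
c_1I_\infty(\chi)\le\int_0^\infty e^{\beta t}|P_tG_2(x)|\dd t\le\big(e^{-\beta}-e^{-\mu_*}\big)\int_0^\infty e^{\beta t}|P_tG_1(x)|\dd t\le c(\mu_*-\beta)I_\infty(\Lambda).
\]
This contradicts \eqref{blow} as $\beta\uparrow\mu_*$. So every element of $\mathcal G$ has constant sign, which forces $\dim\mathcal G=1$. By Lemma~\ref{irr} a nonnegative generator is strictly positive. This proves the first two assertions.

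Suppose $Z'\ne0$ is as in the statement, of degree $\gamma>\gamma_*$. Then $P_t\widehat{Z'}=e^{-\mu(\gamma)t}\widehat{Z'}$, so every coordinate of $\widehat{Z'}$ is strictly positive and dominates a positive multiple of $\chi$. Since $\mu(\gamma)>\mu_*$, the quantity $I_\infty(\chi)$ stays bounded as $\beta\uparrow\mu_*$. This again contradicts \eqref{blow}. To compare two algebraic systems, apply this uniqueness statement to their direct sum.
\end{proof}

In particular each left cell of $W$ has a canonical positive solution $Z$, for all $0<\kappa<\frac12$. We finish by identifying it.

\begin{Corollary}\label{cells}
Let $\Gamma$ be a left cell, and let $\tau$ be the representation of $W$ obtained from its module at $v=1$. Suppose $\cH$ is semisimple, which excludes finitely many $\kappa$. Let $L$ solve \eqref{sys} with $B=0$. Then $Z=Lf$ in a suitable basis, where $f$ is a symmetric polynomial of least degree $d_\sigma$ with values in a constituent $\sigma$ of $\tau$. This constituent is the unique one minimizing $d_\sigma+\kappa c_\sigma$, and $Z$ has degree $d_\sigma+\kappa(c_\sigma-\nu)$. For $W=\mathcal S_N$ the conclusion holds for all $0<\kappa<\frac12$.
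\end{Corollary}

\begin{proof}
The monodromy module and the cell module are analytic deformations of $\tau$. They are isomorphic for small $\kappa$, so their characters agree for all $\kappa$. They are therefore isomorphic whenever $\cH$ is semisimple. For $\mathcal S_N$ and every $\kappa>0$, the monodromy module of an irreducible $\tau$ is a left cell module or the transpose of one \cite[Section~6]{GGOR}. The proof of Theorem~\ref{PF} applies to either, since both are ordered and connected; in this case we take $U$ to be that module. Now apply Theorem~\ref{PF} and \eqref{euler}.
\end{proof}

For a Weyl group, $c_\sigma$ is constant on the constituents of a left cell, and the constituent with least $d_\sigma$ is Lusztig's special representation \cite{Lusztig1}. For $\mathcal S_N$, the components of $f$ span the Specht polynomials of shape $\tau$. When the shape is a rectangle, the result carries over to the torus.

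\begin{Corollary}
Let $\tau$ be a rectangular partition of $N\ge3$, let $0<\kappa<\frac12$, and let $f$ be the symmetric $V_\tau$-valued polynomial of least degree. Write the solution $L$ of \eqref{dsys} in the Kazhdan--Lusztig basis of Corollary~\ref{cells}. At every point of the alcove, the components of the wavefunction $Lf$ are nonzero and have the same argument.
\end{Corollary}

\begin{proof}
Substitute $x_j=(y_j-\ii)/(y_j+\ii)$ with $y_1<\dots<y_N$ real. Then
\[
x_i-x_j=\frac{2\ii(y_i-y_j)}{(y_i+\ii)(y_j+\ii)}.
\]
A rectangle has only one removable box, so $\sum_{j\ne i}\tau((i,j))$ is a scalar for each $i$. Hence the substitution changes \eqref{dsys} into the system \eqref{sys} with $B=0$, up to a nonvanishing scalar factor in $L$. All columns of $\tau$ have the same length, so every Specht polynomial is also multiplied by one common nonvanishing factor. Thus $Lf$ is a nonzero scalar function times $Z(y)$. Every point of the alcove is a rotation of a point of this form, and both $L$ and $f$ are homogeneous.
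\end{proof}

Our proofs require $\kappa\ge0$, since for negative $\kappa$ the process can reach the corners. We conjecture that Theorem~\ref{main} remains true for all $\kappa<0$. It would also be of interest to treat unequal parameters, where the structure constants in \eqref{KL3} can be negative and the proof of Lemma~\ref{res} no longer applies.

\end{document}
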